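# Positive Lyapunov exponents at every coupling for skew-shifts of large fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $r_0$ with the following property. For the skew-shift on $\mathbb T^r$, $r\ge r_0$, the Schrödinger operator with cosine potential has positive Lyapunov exponent at every nonzero coupling, every frequency and every energy in $[-2,2]$. As $r\to\infty$, the ratio of this exponent to that of the Anderson model tends to 1, uniformly down to zero coupling.

## 1. Introduction

Fix a nonconstant real trigonometric polynomial $v$ on $\mathbb T=\mathbb R/\mathbb Z$ with mean zero, for example $2\cos2\pi x$. Along an orbit of the skew-shift $(x_1,\dots,x_r)\mapsto(x_1+\omega,x_2+x_1,\dots,x_r+x_{r-1})$, the last coordinate is
$$\phi_n=x_r+nx_{r-1}+\dots+\tbinom n{r-1}x_1+\tbinom nr\omega .\tag{1}$$
We take $x$ uniformly distributed on $\mathbb T^r$. For this, or any other stationary sequence $\phi$, put
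$$(H\psi)_n=\psi_{n+1}+\psi_{n-1}+V_n\psi_n,\qquad V_n=\lambda v(\phi_n),$$
$$L_\phi(\lambda,E)=\lim_{n\to\infty}\frac1n\,\mathbb E\log\Big\|\prod_{j=n}^1\begin{pmatrix}E-V_j&-1\\1&0\end{pmatrix}\Big\|.$$

A long-standing conjecture says that for $r\ge2$ and irrational $\omega$, the exponent is positive for all $\lambda>0$; see [B1, Ch. 15], [HLS2], [K2]. This fails for $r=1$.

### Previous results

- At large coupling, positivity follows from Herman's argument [H]. Localization for $r=2$ is due to Bourgain, Goldstein and Schlag [BGS].
- For $r=2$ and small $\lambda$, Bourgain [B2] proved positivity for most energies. The frequency must lie in a set of small numbers that depends on $\lambda$.
- For large $r$, Krüger [K1] proved $L\ge c\lambda^2$ away from $0,\pm2$, outside a set of energies of small measure. He needs $\lambda\ge\lambda_1(r)>0$, so the dimension must tend to infinity as $\lambda\to0$.
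- For a special function of two coordinates and Diophantine $\omega$, Krüger [K2] obtained positivity at every coupling. It holds on a small neighbourhood of $E=0$ that depends on $\lambda$ and $\omega$.
- Han, Lemm and Schlag gave a conditional finite-size criterion [HLS1] and perturbative evidence [HLS2].
- Shi and Wen [ShW] proved localization at all couplings for the unbounded potential $\tan\pi(\theta+n^2\alpha)$, using algebraic properties of the tangent.

To my knowledge, there was no fixed skew-shift for which the cosine model was known to have positive exponent on part of its spectrum at all small couplings.

### New results

**Theorem 1.** There are $r_0$ and $c>0$, depending only on $v$, such that the sequence (1) satisfies
$$L_\phi(\lambda,E)\ge c\log(1+\lambda^2)$$
for all $r\ge r_0$, all $\omega\in\mathbb R$, all $\lambda>0$ and all $E\in[-2,2]$.

This follows from a universality theorem. Call a stationary sequence $\phi\in\mathbb T^{\mathbb Z}$ **$s$-invariant** if its law is unchanged by adding any real polynomial in $n$ of degree at most $s$. By Lagrange interpolation, any $s+1$ of its terms are then independent and uniform. The sequence (1) is $(r-1)$-invariant. An i.i.d. uniform sequence is $s$-invariant for every $s$, and we write $L_{\rm iid}$ for its exponent.

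**Theorem 2.** For every $\varepsilon>0$ there is $s_0=s_0(v,\varepsilon)$ such that every $s_0$-invariant sequence satisfies
$$|L_\phi(\lambda,E)-L_{\rm iid}(\lambda,E)|\le\varepsilon\,L_{\rm iid}(\lambda,E)\qquad(0<\lambda\le1,\ |E|\le2).$$
In this range $L_{\rm iid}\asymp\lambda^2/(4-E^2+\lambda^{4/3})$.

In particular, for $0<|E|<2$, the weak-coupling formula $L\sim\lambda^2\int v^2/(2(4-E^2))$ of [PF] holds up to a factor $1\pm\varepsilon$ in a fixed dimension.

**Corollary 3.** Let $r\ge r_0$, let $\omega$ be irrational and let $\lambda>0$.

1. For every $x$, the operator has no absolutely continuous spectrum in $(-2,2)$.
2. For almost every $x$ and almost every boundary condition, the half-line operator has pure point spectrum in $(-2,2)$, with exponentially decaying eigenfunctions.
3. The density of states gives $[-2,2]$ mass at least $1-C\lambda^{2/3}$.

The constant $r_0$ is very large and is not computed. The case $r=2$, energies outside $[-2,2]$, and localization on the whole line are not settled here.

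### Idea of the proof

Measure time in units of the expected localization length. On boundedly many units, an $s$-invariant sequence behaves like an independent one. The problem is to exclude cancellation at all larger scales, uniformly in $\lambda$ and without a Wegner estimate.

The transfer matrices describe a path in hyperbolic space, and cancellation means that this path retraces itself. Suppose two short, distant pieces retrace each other. We show that the rotation number of the stretch between them then barely responds to perturbations that vanish on both pieces. But rotation numbers are additive up to a bounded error, whether or not cancellation occurs. A central limit argument therefore shows that the response is seldom small. This replaces the avalanche principle of [GS].

**Conventions.** Each estimate below holds for $s$-invariant sequences once $s$ is large in terms of the fixed parameters in that estimate. For a given $\varepsilon$, only finitely many choices of these parameters are used. Neither the constants nor the required $s$ depend on $\lambda$, on $E$, on the law of $\phi$, or on the scale $N$. Perturbing polynomials are real and have degree at most $s$. We write $\|\cdot\|_p$ for $L^p$ norms of random variables.

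## 2. Rescaling and basic estimates

Replacing $(E,v)$ by $(-E,-v)$ if necessary, write $E=2\cos k$ with $0\le k\le\pi/2$. Let $0<\lambda\le1$ and $\varkappa=\max(k,\lambda^{2/3})$. Let $m=m(E)=m(-E)$ be the least power of two with $m\ge4\varkappa^2/\lambda^2$. Then $m\ge4$ and $\varkappa m\ge4$. If $\varkappa>k$, then also $\varkappa m\le8$.

In the coordinates $(\psi_n,(\psi_n-\psi_{n-1})/\varkappa)$, the one-step matrix is $A_n=R\,U(-V_n/\varkappa)$, where
$$R=\begin{pmatrix}E-1&\varkappa\\(E-2)/\varkappa&1\end{pmatrix},\qquad U(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}.$$
We have $R^j=\cos(jk)+\frac{\sin jk}{\sin k}(R-\cos k)$ and $\|R-\cos k\|\le C\varkappa$. Hence $\|R^j\|\le C$ for $|j|\le m$. For $V_n=\lambda\zeta_n$ this gives
$$A_m\cdots A_1=R^m\prod_{n=m}^1(1+m^{-1/2}\zeta_nB_n),\qquad\|B_n\|\le C,\tag{2}$$
with deterministic matrices $B_n$.

We group the sites into *cells* of $m$ sites. An interval $I=[a,b)$ with integer endpoints stands for the sites $am\le n<bm$, and $|I|=b-a$. Let $M_I$ be its transfer matrix and put $u_I=\log\|M_I\|$. A subscript $t$ means $[t,t+1)$. We write $\phi+Q$ for the sequence $\phi_n+Q(n/m)$.

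### Rotation

Put $\alpha(M)=\frac12(M_{11}+M_{22}+iM_{21}-iM_{12})$, so that $|\alpha(M)|\le\|M\|$. A matrix in $SL_2(\mathbb R)$ acts on $\mathbb R^2=\mathbb C$ by $z\mapsto\alpha z+\alpha'\bar z$, where $|\alpha|^2-|\alpha'|^2=1$. So for real matrices $|\alpha(M)|\ge\max(1,\|M\|/2)$, and $\alpha(MM')/(\alpha(M)\alpha(M'))$ has positive real part.

Let $\theta_I$ be the increment of $\arg\alpha(M_I)$ along any path of real potentials from $0$ to $V$. For adjacent intervals,
$$|\theta_{I\cup I'}-\theta_I-\theta_{I'}|\le\pi.\tag{3}$$
For a fixed nonzero vector $e$, the increment of $\arg(M_Ie)$ differs from $\theta_I$ by at most $\pi$. Let $n_I(V)$ count the Dirichlet eigenvalues below $E$. Sturm oscillation theory then gives, with a fixed sign,
$$\theta_I=\pm\pi\big(n_I(V)-n_I(0)\big)+O(1).\tag{4}$$

Define the **spin** of $I$ under $Q$ by
$$\xi_I^Q=\theta_I(\phi+Q)-\theta_I(\phi).$$
Spins have mean zero and are additive up to $2\pi$. Fix an irrational $y_0\in(0,1)$, and write $Y_I$ for the spin under the constant polynomial $y_0$.

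### Two facts from function theory

**(F1)** Let $f$ be holomorphic near $|z|\le2$, with $|f|\le e^S|f(0)|$ and no zeros on $[0,1]$. Then $\arg f$ has total variation at most $CS$ on $[0,1]$.

Indeed, Jensen's formula gives $O(S)$ zeros in $|z|<3/2$. Divide by their Blaschke factors and apply the Borel–Carathéodory inequality.

**(F2)** Let $w$ be subharmonic near $|z|\le2$, with $0\le w\le S$. For $\eta\le1/4$,
$$\int_0^1\Big(\sup_{|z-x|\le\eta}w(z)-w(x)\Big)dx\le CS\sqrt\eta .$$

Indeed, on $|z|<3/2$ write $w$ as a logarithmic potential of mass $O(S)$ plus a harmonic function. The latter has gradient $O(S)$ on $|z|\le5/4$. Then use $\int_0^1\log(1+\eta/|x-\zeta|)\,dx\le C\sqrt\eta$.

### One cell

The next proof is a discrete form of a rough path estimate [Ly].

**Lemma 4.** Let the $\zeta_n$ be complex, centred, $s$-wise independent and bounded by $b$. Then $\big\|\log\|A_m\cdots A_1\|\big\|_p\le C(p,b)$.

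*Proof.* Let $D$ be a dyadic set of $2^{-j}m$ sites. Write the corresponding part of the product in (2) as $\Pi_D=1+S_D+S_D'+\mathcal R_D$, where $S_D$ is linear and $S'_D$ is quadratic in $\zeta$. For independent variables, the martingale inequality $\|\sum d_n\|_q\le C\sqrt q\,(\sum\|d_n\|_q^2)^{1/2}$ gives
$$\|S_D\|_q\le C\sqrt q\,2^{-j/2},\qquad\|S'_D\|_q\le Cq\,2^{-j}.\tag{5}$$
For even $q\le s/2$, the same bounds hold under $s$-wise independence. Therefore
$$\Lambda=1+\max_{j,D}2^{0.4j}\big(\|S_D\|+\|S'_D\|^{1/2}\big)$$
is bounded in $L^q$ for such $q>10$.

Put $\delta_j=\Lambda2^{-0.4j}$, and let $z_j$ be the largest $\|\mathcal R_D\|$ at level $j$. It vanishes at the level of single sites. If $\delta_j\le1$, then
$$z_{j-1}\le2z_j+C(\delta_j^3+\delta_jz_j+z_j^2).$$
Since $2^{1.2}>2$, induction gives $z_j\le C\delta_j^3$ as long as $\delta_j\le c$. So the product splits into at most $C\Lambda^{5/2}$ factors of bounded norm. This is also true if no level has $\delta_j\le c$, because then $m\le C\Lambda^{5/2}$. ∎

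Suppose the $\zeta_n$ depend holomorphically on $z$ and satisfy the hypotheses for every $|z|\le3$. The sub-mean inequality then gives the same bound for the supremum over $|z|\le2$. Apply this to $z\zeta_n$, and use (F1) and (3). We obtain
$$\|u_I\|_p+\|\theta_I\|_p\le C_p|I|.\tag{6}$$

For a stationary potential with integrated density of states $\mathcal N_V$, we have $\mathbb En_I=m|I|\mathcal N_V(E)+O(1)$. So if $V$ is also real, centred, $s$-wise independent and $O(\lambda)$, then (4) gives
$$|\mathcal N_V(E)-\mathcal N_0(E)|\le C/m(E)\qquad(|E|\le2).\tag{7}$$

**Lemma 5.** If $|Q|\le\eta\le1$ on $I$, then
$$\mathbb E\sup_{|z|\le2}\big(u_I(\phi+zQ)-u_I(\phi)\big)+\mathbb E|u_I(\phi+Q)-u_I(\phi)|+\mathbb E|\xi_I^Q|\le C\sqrt\eta\,|I|.$$

*Proof.* The function $w(z)=u_I(\phi+zQ/\eta)$ satisfies $\mathbb E\sup_{|z|\le2}w\le C|I|$. By this and (6), we may assume $\eta\le1/8$. The law of $w$ is invariant under real translations, so (F2) bounds the first term. The second term is at most twice the first, since the difference has mean zero.

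Finally, $\arg\alpha(M_I(\phi+zQ/\eta))$ has $\lfloor1/\eta\rfloor$ consecutive increments on $[0,1]$, each distributed as $\xi_I^Q$. Apply (F1). ∎

**Lemma 6.** Fix $n$ and a bounded continuous function $F$ on $C(\mathbb T,SL_2(\mathbb R))^n$. Evaluate $F$ on the loops $y\mapsto M_t(\phi+y)$, $0\le t<n$. Then $\mathbb EF-\mathbb E_{\rm iid}F\to0$ as $s\to\infty$, uniformly in $\lambda$, $E$ and the law. The same holds for $F=u_{[0,n)}$.

*Proof.* Take any sequence of parameters and laws with $s\to\infty$. The loops are tight, by Lemma 4 for complex $y$ and Cauchy's estimate. So it suffices to consider finitely many values of $y$.

Replace each $\Pi_D$ at level $j$ by $1+S_D+S_D'$, using single sites if $2^j>m$. For $j$ large in terms of $\Lambda$, this changes $M_t$ by at most $C(\Lambda)2^{-0.2j}$. Indeed, $\sum_D\|\mathcal R_D\|\le C\Lambda^32^{-0.2j}$. Also, every partial product is bounded by $C(\Lambda)$, since it consists of at most two dyadic factors from each level.

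For fixed $j$, the approximants are continuous functions of $R^m$ and of boundedly many variables $S_D,S_D'$. Pass to a subsequence along which $R^m$ and the i.i.d. joint law of these variables converge. By (5), the limit has exponential tails, so it is determined by its moments. Each fixed moment under $\phi$ eventually equals the i.i.d. moment. Hence both laws have the same limit. Now let $j\to\infty$.

The last assertion follows from the uniform integrability in (6). ∎

## 3. The independent model

**Lemma 7.** For i.i.d. phases there are constants $c,c_0,\ell_*>0$ such that

(a) $mL_{\rm iid}\ge c$;

(b) $\mathbb EY_I^2\ge c_0|I|$ whenever $|I|\ge\ell_*$.

*Proof of (a).* We use the representation method of [F] and [SVW]. Let $\Pi$ be the natural unitary representation of $SL_2(\mathbb R)$ on $L^2(\mathbb{RP}^1)$, and put $T=\mathbb E\,\Pi(A_1)$. Since $\langle\Pi(g)1,1\rangle\ge\|g\|^{-1}$, Jensen's inequality gives $mL_{\rm iid}\ge-\log\|T^m\|$.

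Suppose that along a sequence of parameters there are unit vectors $f$ with $\|T^mf\|\to1$. Put $f_n=T^nf$. For independent copies $V,V'$ of $V_1$,
$$\mathbb E\big\|\Pi\big(U((V-V')/\varkappa)\big)f_n-f_n\big\|^2=2\big(\|f_n\|^2-\|f_{n+1}\|^2\big).$$
The right side is $o(1/m)$ for all but $o(m)$ indices $n<m$. Call these indices good.

For good $n$, the vector $f_n$ is invariant up to $o(m^{-1/2})$ under some $U(x)$ with $|x|\asymp m^{-1/2}$. In the slope coordinate, $U(x)$ is translation by $x$. Iterating, we see that $|f_n|^2$ gives mass $o(1)$ to every bounded set of slopes. So it concentrates at the vertical direction.

Choose good indices $n$ and $n+j$ with $j=\lceil1/(2\varkappa)\rceil\le m/2$, and let $B=A_{n+j}\cdots A_{n+1}$. Then
$$\mathbb E\|\Pi(B)f_n-f_{n+j}\|^2=\|f_n\|^2-\|f_{n+j}\|^2\to0 .$$
Also $\mathbb E\|B\|^2\le C$, by (2) and independence. Thus $B$ asymptotically fixes the vertical direction in probability, and so $\mathbb EB_{12}\to0$. But $\mathbb EB_{12}=\varkappa\sin(jk)/\sin k\ge c$, because $jk\le(1+\pi)/2$. This is a contradiction.

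*Proof of (b).* It suffices to find an interval $I_0$ of bounded length with
$$\mathbb E(|Y_{I_0}|-4\pi)_+^2\ge c.\tag{8}$$
Indeed, for $I\supset I_0$, the conditional expectation of $Y_I$ given the phases in $I_0$ is within $4\pi$ of $Y_{I_0}$. Bessel's inequality over disjoint translates of $I_0$ then gives (b).

First let $\lambda$ be small, so that $m$ is large. Choose a real trigonometric polynomial $h$ with $\int h=\int h\,v(\cdot+y_0)=0$ and $\int hv=1$. This is possible because $y_0$ is irrational. For a large constant $A$, put
$$E'=2\cos(k+A/m),\qquad\eta=(E-E')/\lambda=O_A(m^{-1/2}).$$
Give the phases the i.i.d. density $1+\eta h$. Then $\lambda v(\phi_n)$ has mean $E-E'$, while $\lambda v(\phi_n+y_0)$ is centred.

Apply (4), and (7) at both $E$ and $E'$, noting that $m(E')\ge m/4$. The tilted mean of $Y_{[0,1)}$ has absolute value at least
$$\pi m|\mathcal N_0(E')-\mathcal N_0(E)|-C=A-C,$$
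where $C$ does not depend on $A$. Fix $A$ with $A-C\ge4\pi+1$. The tilted density on one cell has $L^2$ norm $(1+\eta^2\int h^2)^{m/2}\le C_A$. Cauchy–Schwarz now gives (8) for all $\lambda$ below some $\lambda_0$.

For $\lambda_0\le\lambda\le1$, the number $m$ is bounded. The continuous function $x\mapsto\mathcal N_0(E-\lambda v(x))$ is nonconstant, so it is not $y_0$-periodic. Use (4), monotonicity of eigenvalue counts, and compactness in $(\lambda,E)$. They give an arc of length at least $c$ such that $|Y_{I_0}|\ge c|I_0|-C$ whenever all phases in $I_0$ lie in that arc. This proves (8). ∎

## 4. Decoupling

Let $N$ be a large parameter. All intervals now lie in $[-N^2,N^2]$. We use the following terms.

- $X\prec a$ means that $\|X\|_p\le C_{p,\tau}N^\tau a$ for every $p<\infty$ and $\tau>0$, once $s$ is large in terms of $p$ and $\tau$.
- An event is **rare** if, in the same sense, its probability is $O(N^{-A})$ for every $A$. If $X\prec a$, then $\{|X|>N^\tau a\}$ is rare for each $\tau>0$.
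- A polynomial is **moderate** if its degree is $O(1)$ and its coefficients are at most $N^{O(1)}$ in size.
- A function $f(\phi)$ is **tame on $I$** if it depends only on the phases in $I$ and, for some constant $b$, satisfies $f\prec N^b$ and
$$\mathbb E|f(\phi+Q)-f(\phi)|\le CN^b\eta^{1/b}\quad\text{whenever }|Q|\le\eta\le1\text{ on }I.$$

By interpolation, the last bound also holds in every $L^p$, with other exponents. Tameness is therefore preserved by sums of $N^{O(1)}$ terms, products of $O(1)$ terms, Lipschitz functions, square roots, and translations $f\mapsto f(\cdot+Q)$. Both $u_I$ and $\theta_I$ are tame, by (6) and Lemma 5.

Let $\mathbb A_df(\phi)$ be the average of $f(\phi+P)$ over polynomials $P$ of degree at most $d$, with independent coefficients uniform in $[-N^d,N^d]$.

**Lemma 8.** Let $f$ be tame on $I$, let $Q$ be moderate, and put $\xi=f(\phi+Q)-f(\phi)$. Let $g_1,\dots,g_k$ be tame on $I_1,\dots,I_k$. Assume, for fixed $k$ and $\tau>0$, that
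$$\operatorname{dist}(I,I_i)\ge N^\tau\max(|I|,|I_i|)\quad\text{for all }i.$$
Then for every $A$ and all sufficiently large $d$,
$$\|\mathbb A_d[\xi g_1\cdots g_k]\|_1\le CN^{-A}.$$
In particular, $|\mathbb E[\xi g_1\cdots g_k]|\le CN^{-A}$.

*Proof.* We first construct a polynomial cutoff. Let $t_0$ and $t_i$ be the centres of $I$ and $I_i$, numbered so that $|t_i-t_0|$ increases. Put
$$l(t)=\prod_{i=1}^k\Big(\frac{t-t_i}{t_0-t_i}\Big)^{a_i},$$
with positive integers satisfying $\tau a_j\ge\tau+2\sum_{i<j}a_i$. On $I$ we have $l=1+O(N^{-\tau})$.

On $I_j$, factor $j$ is $O(N^{-\tau a_j})$, the later factors are $O(1)$, and each earlier factor is $O(N^{2a_i})$. Hence $l=O(N^{-\tau})$ there. So $\chi=1-(1-l^a)^a$ is moderate, equals $1+O(N^{-\tau a})$ on $I$, and is $O(N^{-\tau a})$ on every $I_j$.

Put $g=g_1\cdots g_k$ and $F=\xi g$. Choose an integer $n=N^{O(1)}$ with $\|f\|_2\|g\|_2/n\le CN^{-A}$. If $a$ is large, tameness gives, for $0\le j<n$,
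$$F(\phi+j\chi Q)=\big[f(\phi+(j+1)Q)-f(\phi+jQ)\big]g(\phi)+O_{L^1}(N^{-A}).$$
The average over $j$ telescopes, so it is $O_{L^1}(N^{-A})$.

For large $d$, translation by $j\chi Q$ changes the law of $P$ by $O(N^{-d/2})$ in total variation. Thus $\mathbb A_dF$ is within $O_{L^1}(N^{-A})$ of $\mathbb A_d$ applied to that average. ∎

**Lemma 9.** Let $f_1,\dots,f_n$ be uniformly tame on disjoint intervals of equal length. Let $Q$ be moderate, and put $\xi_i=f_i(\phi+Q)-f_i(\phi)$. For even $p$ and $\tau>0$,
$$\Big\|\sum\xi_i\Big\|_p\le CN^\tau\sqrt n\,\max_i\|\xi_i\|_p+C.$$
In particular, if $f_i\prec a$ with $a\ge1$, then for each fixed $d$,
$$\sum\xi_i\prec a\sqrt n,\qquad\sum(f_i-\mathbb A_df_i)\prec a\sqrt n.$$

*Proof.* We may assume $n\ge N^\tau$. Expand the $p$-th power. By Lemma 8, the terms in which some index is more than $N^\tau+1$ away from all the others contribute $O(1)$. In each remaining term, the indices form at most $p/2$ clusters. There are $O((nN^\tau)^{p/2})$ such terms, and Hölder's inequality bounds each one. The last assertion follows by averaging over $Q=P$. ∎

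**Lemma 10.** If $Q$ is moderate, then $\xi_I^Q\prec|I|^{1/2}$. If also $I$ is dyadic and $|Q|\le\eta\le1$ on $I$, then
$$\|\xi_I^Q\|_2\le C_\tau N^\tau\big(\eta^{1/6}|I|^{1/2}+1\big).$$

*Proof.* Any interval is a union of $O(\log N)$ dyadic intervals, so let $I$ be dyadic. Write $\theta_I=\sum_D\vartheta_D$, summed over the dyadic $D\subset I$. Here $\vartheta_D=\theta_D$ if $D$ is a cell. Otherwise $\vartheta_D$ is $\theta_D$ minus the values of $\theta$ on the two halves of $D$.

Each $\vartheta_D$ is tame and bounded in $L^p$, by (3) and (6). Applying Lemma 9 at each level gives the first bound.

The difference $\vartheta_D(\phi+Q)-\vartheta_D(\phi)$ is $O(\sqrt\eta\,|D|)$ in $L^1$ and $O(1)$ in $L^4$. So it is $O(\eta^{1/6}|D|^{1/3})$ in $L^2$. Apply Lemma 9 again, and sum $(|I|/\ell)^{1/2}\eta^{1/6}\ell^{1/3}$ over powers of two $\ell$. ∎

**Trimmed spins.** Let $I$ be dyadic of length $\ell\in[N^{1/2},N]$. Delete $\lceil\ell^{0.8}\rceil$ cells at each end, and cut the rest into pieces of length $\asymp\ell^{0.6}$. Let $\tilde\xi_I^Q$ be the sum of the spins of these pieces. By (3) and Lemma 10,
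$$\xi_I^Q-\tilde\xi_I^Q\prec\ell^{0.4}.\tag{9}$$
Consider a product of trimmed spins of the same length, in which some interval occurs exactly once. It expands into $N^{O(1)}$ terms, and Lemma 8 applies to each of them.

We next show that the variance of the spin survives at all scales. For a union $D$ of dyadic intervals of length $\ell$, let $\Sigma_\ell(D)$ be the sum of $Y_I^2$ over these intervals.

**Lemma 11.** Given $\delta>0$, there is $\ell_0$ such that the following holds for large $s$. There are random variables $Z(t)\ge0$ with $\mathbb EZ(t)\le\delta$ such that
$$\Sigma_\ell(J)\ge\sum_{t\in J}\big(c_0-Z(t)\big)\tag{10}$$
for all powers of two $\ell\ge\ell_0$ and all dyadic $J$ with $|J|\ge\ell^{1.001}$.

*Proof.* Let $\ell^*$ be the largest power of two not exceeding $\ell^{1.001}$. Let $D$ be dyadic of length $\ell^*$, and put $n=\ell^*/\ell$. By stationarity we may use the preceding lemmas with $N=\ell$. By (3) and (9),
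$$\Sigma_{2\ell}(D)-\Sigma_\ell(D)-2\sum_{(I,I')}\tilde Y_I\tilde Y_{I'}\prec n\ell^{0.9},$$
where $(I,I')$ runs over the pairs of dyadic siblings of length $\ell$ in $D$.

By Lemma 8, distinct terms of this sum are orthogonal up to $O(N^{-A})$. So the sum has $L^2$ norm at most $C\ell^{1+\tau}\sqrt n$. For $t\in D$, put
$$Z_\ell(t)=|\Sigma_{2\ell}(D)-\Sigma_\ell(D)|/|D|.$$
Then $\mathbb EZ_\ell(t)\le C\ell^{-c}$.

For $t$ in a dyadic interval $D$ of length $\ell_0^*$, put $Z_*(t)=(c_0-\Sigma_{\ell_0}(D)/|D|)_+$. In the i.i.d. model, independence and Lemmas 7(b) and 10 give $\mathbb EZ_*\le C\ell_0^{-c}$.

Set $Z=Z_*+\sum_{\ell\ge\ell_0}Z_\ell$. Choose $\ell_0$ large. Then choose $s$ so large that Lemma 6 transfers the bound on $\mathbb EZ_*$ with error at most $\delta/2$. Inequality (10) follows by telescoping. ∎

## 5. The spin is seldom small

Fix
$$\beta=10^{-5},\qquad\gamma=\beta^2/1000.$$
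Let $N$ be a large power of two, and put $\rho=N^{-10\beta}$. Let $K$, $b$ and $\ell$ be the largest powers of two not exceeding $N^\gamma$, $N^{1-\beta}$ and $N^{0.99}$, respectively. A **brick** is a dyadic interval of length $b$.

Fix dyadic intervals
$$G'\subset[-KN,0),\quad|G'|=N/K^2,\qquad G\subset[N/K,N),\quad|G|=N/K^4.\tag{11}$$
Let $t'$ be the centre of $G'$. Two bricks $J_1,J_2\subset G$ form a **separated pair** if their centres satisfy $t_2-t_1\ge N/K^{24}$. For such a pair, let $\mathsf M$ be the union of the bricks contained in the middle third of $[t_1,t_2]$, and define
$$Q(t)=\rho\Big(\frac{(t-t_1)(t_2-t)}{K^2N^2}\Big)^{20/\beta}\Big(\frac{t-t'}{t_1-t'}\Big)^{10/\gamma}.$$
This polynomial is moderate, and direct inspection gives:

- **(Q1)** $|Q|\le C\rho$ on the convex hull of $G'\cup G$.
- **(Q2)** $|Q|\le CN^{-10}$ on $G'$, and within distance $2N^{1-\beta/2}$ of $t_1$ or $t_2$.
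- **(Q3)** $Q\ge cN^{-11\beta}$ and $|Q'/Q|\le CK^{24}/N$ on $\mathsf M$.

Let $X$ be the spin under $Q$ of the gap between $J_1$ and $J_2$. Let $g$ be the continuous function that equals 1 on $[-1,1]$, vanishes outside $[-2,2]$, and is linear in between. Put
$$\Psi_{J_1J_2}=g\big(X/N^{1/4}\big)\Big(1-g\Big(\frac{4\Sigma_\ell(\mathsf M)}{c_0|\mathsf M|}\Big)\Big).$$
This function is tame and takes values in $[0,1]$. It detects a small spin in the presence of a large variance.

**Lemma 12.** For every $\varepsilon>0$ there is $d$ such that
$$\mathbb E\Big(\mathbb A_d\big[u_{J_1}u_{J_2}(\Psi_{J_1J_2}-\varepsilon^2)\big]\Big)_+\le Cb^2N^{-\beta/2}.$$

*Proof.* Choose a polynomial $q$ that is strictly positive on $\mathbb R$, has $q(0)\ge3$, and has standard Gaussian mean at most $\varepsilon^2$. Such a $q$ exists because polynomials are dense in $L^2$ of the Gaussian measure plus a point mass at 0: take a suitable square and add a small constant. Expand $q=\sum_{k\le k_0}q_k\mathrm{He}_k$ in monic Hermite polynomials. Then $q_0\le\varepsilon^2$.

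Let $\mathcal I$ be the family of dyadic intervals of length $\ell$ in $[t_1+N^{1-\beta/2},\,t_2-N^{1-\beta/2}]$. It has $O(N^{0.01})$ members and covers $\mathsf M$. Write $\tilde\xi_I=\tilde\xi_I^Q$. By Lemma 8, we can fix $d$ so that
$$\sum_{I_1<\dots<I_k\text{ in }\mathcal I}\big\|\mathbb A_d[u_{J_1}u_{J_2}\tilde\xi_{I_1}\cdots\tilde\xi_{I_k}]\big\|_1\le C\qquad(1\le k\le k_0).\tag{12}$$

Let $P$ be the random polynomial defining $\mathbb A_d$, and put $\phi'=\phi+P$. Then $\phi'$ has the same law as $\phi$. Define
$$\sigma^2=\sigma^2(\phi)=\mathbb A_d\sum_{I\in\mathcal I}\tilde\xi_I^2.$$
For every moderate $Q_1$, Lemmas 9 and 10 give
$$\tilde\xi_I(\phi')\prec N^{0.495},\qquad\sum_{I\in\mathcal I}\tilde\xi_I^2(\phi'+Q_1)-\sigma^2\prec N^{0.995}.\tag{13}$$
We distinguish two cases. Note that $\sigma$ does not depend on $P$.

*Case 1: $\sigma\ge N^{0.499}$.* Put $x_I=\tilde\xi_I(\phi')/\sigma$. Let $p_j$ and $e_k$ be the power sums and elementary symmetric functions of the $x_I$. By (13), outside a rare event we have $p_2=1+o(1)$ and $\max|x_I|=o(1)$. The identity
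$$\sum_ke_kz^k=\exp\big(p_1z-p_2z^2/2+p_3z^3/3-\cdots\big)$$
then gives $k!\,e_k=\mathrm{He}_k(p_1)+o(1)(1+|p_1|)^k$. Since $q(x)\ge c(1+|x|)^{k_0}$, it follows that
$$\tilde q:=\sum_kq_k\,k!\,e_k\ge\tfrac12q(p_1)>0.$$

Consider the two ends of the gap that are not covered by $\mathcal I$. By (Q2) and Lemma 5, their spins are at most 1 in size, outside an event of probability $O(N^{-4})$. Outside this event and a rare one, (9) gives $|X(\phi')-\sigma p_1|\le N^{0.41}$. There, $\Psi(\phi')>0$ forces $p_1=o(1)$, and hence $\tilde q\ge1$.

So $\Psi(\phi')\le\tilde q$ outside these events. The rare events contribute $O(1)$, because $\tilde q\prec N^{k_0}$ in this case. On the other exceptional event we still have $\Psi\le\tilde q+1$, so it also contributes $O(1)$. By (12), the $P$-average of $u_{J_1}(\phi')u_{J_2}(\phi')\,\tilde q$ equals
$$q_0\,\mathbb A_d[u_{J_1}u_{J_2}]+O_{L^1}(1).$$
Thus Case 1 contributes $O(1)$ to the expectation in the lemma.

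*Case 2: $\sigma<N^{0.499}$.* Let $I\in\mathcal I$ with $I\subset\mathsf M$. By (Q1) and (Q3), there is a positive integer $j_I\le CN^{11\beta}$ with $|j_IQ-y_0|\le C\rho$ on $I$. Lemma 10 and (9) give
$$Y_I(\phi')=\sum_{0\le j<j_I}\tilde\xi_I(\phi'+jQ)+r_I,\qquad\mathbb Er_I^2\le CN^{-\beta}\ell.$$
By Cauchy–Schwarz and (13), outside a rare event,
$$\Sigma_\ell(\mathsf M)(\phi')\le CN^{0.998+22\beta}+2\sum_{I\subset\mathsf M}r_I^2.$$
The first term is $o(|\mathsf M|)$. The second is at most $c_0|\mathsf M|/8$ outside an event of probability $O(N^{-\beta})$. Hence the probability that Case 2 holds and $\Psi(\phi')\ne0$ is $O(N^{-\beta})$. Cauchy–Schwarz and (6) bound its contribution by $Cb^2N^{-\beta/2}$. ∎

## 6. Cancellation forces a small spin

Write $u(t,t')=u(t',t)=u_{[t,t')}$. Even for complex potentials, $2u(t,t')$ is the distance between two points $o_t,o_{t'}$ of hyperbolic 3-space. They are the images of the base point under the inverse transfer matrices from a fixed time to $t$ and $t'$.

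We use Gromov's tree approximation [GH, Ch. 2]: *any six points of hyperbolic 3-space can be mapped to a metric tree so that all distances change by at most an absolute constant.*

For $I=[a_1,a_2)$ and $I'=[a_3,a_4)$ with $a_2\le a_3$, abbreviate $u(a_i,a_j)$ to $u_{ij}$ and put
$$S_0=u_{12}+u_{34},\qquad S_1=u_{13}+u_{24},\qquad S_2=u_{14}+u_{23}.$$
Each of these sums is at most the maximum of the other two, plus an absolute constant. Define the **overlap**
$$\operatorname{ov}(I,I')=\tfrac12|S_1-S_2|.$$
In a tree, this is the length of the intersection of the two geodesics. It has three elementary properties:

- $\operatorname{ov}(I,I')\le u_{I'}$, by the triangle inequality.
- It is subadditive when $I'$ is subdivided, because $S_1-S_2$ is additive.
- For adjacent intervals, $2\operatorname{ov}(I,I')=u_I+u_{I'}-u_{I\cup I'}$.

Given $Q$, call an interval $D$ **$h$-stable** if $u_D(\phi+zQ)\le u_D(\phi)+h$ for all complex $|z|\le2$.

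**Lemma 13.** Suppose that $I$ and $I'$ are 1-stable. Suppose also that the four intervals occurring in $S_1$ and $S_2$ are $h$-stable, where $h\le\operatorname{ov}(I,I')$. Then the spins under $Q$ of $I$, of $I'$ and of the gap $[a_2,a_3)$ are bounded by an absolute constant.

*Proof.* The spins of $I$ and $I'$ are bounded by (F1). Let $S_i(z)$ denote the sums at $\phi+zQ$, and suppose that $S_1(0)\ge S_2(0)$. For $|z|\le2$,
$$S_2(z)\le S_2(0)+2h\le S_1(0),\qquad S_0(z)\le S_0(0)+2\le S_1(0)+C.$$
Hence $S_1(z)\le S_1(0)+C$ on the whole disc. So the holomorphic function
$$f(z)=\alpha\big(M_{[a_1,a_3)}(\phi+zQ)\big)\,\alpha\big(M_{[a_2,a_4)}(\phi+zQ)\big)$$
satisfies $|f(z)|\le C|f(0)|$. By (F1), the increment of $\arg f$ along $[0,1]$ is bounded.

By (3), this increment equals twice the spin of the gap, plus the spins of $I$ and $I'$, plus $O(1)$. If $S_2(0)>S_1(0)$, argue in the same way with the two intervals occurring in $S_2$. ∎

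Let $Z$ be as in Lemma 11, and let $N$ be so large that $\ell\ge\ell_0$. Call a brick **quiet** if it lies in an interval $D$ with $\sum_{t\in D}Z(t)>c_0|D|/10$, where $D$ is contained in a dyadic interval of length $N$. For a union $I$ of bricks, put
$$\operatorname{len}(I)=\sum_{\text{bricks }J\subset I}u_J,\qquad\operatorname{qu}(I)=\sum_{\text{quiet bricks }J\subset I}u_J.$$
Below, $\mathcal E$ denotes a nonnegative random error.

**Proposition 14.** For $\varepsilon>0$ and $G',G$ as in (11),
$$\operatorname{ov}(G',G)\le\varepsilon\operatorname{len}(G)+\operatorname{qu}(G)+\mathcal E,\qquad\mathbb E\mathcal E\le C_\varepsilon|G|K^{-4}.$$

*Proof.* Put $h=N^{1-2\beta}$. Let $\mathcal T$ be the set of bricks $J\subset G$ that are not quiet and satisfy $\operatorname{ov}(G',J)\ge h$. By subadditivity,
$$\operatorname{ov}(G',G)\le\sum_{J\in\mathcal T}u_J+\operatorname{qu}(G)+C|G|N^{-\beta}.\tag{14}$$

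*Step 1: stability.* For each separated pair, with its polynomial $Q$, we require two things. First, $G'$, $J_1$ and $J_2$ are 1-stable. Second, the intervals joining an endpoint of $G'$ to an endpoint of $J_1$ or $J_2$ are $h$-stable.

By (Q1), (Q2) and Lemma 5, this fails with probability at most
$$CN^{-4}+C\sqrt\rho\,KN/h\le CKN^{-3\beta}.$$
There are $O(N^{2\beta})$ pairs. So all the requirements hold outside an event of probability $O(KN^{-\beta})$. On that event we use $\operatorname{ov}(G',G)\le u_G$. By Cauchy–Schwarz, this gives an admissible error.

*Step 2: pairs in $\mathcal T$.* Assume the requirements hold, and let $J_1,J_2\in\mathcal T$ be separated. Apply Lemma 13 to $(G',J_1)$ and to $(G',J_2)$, and subtract the spins of the two gaps. This gives $|X|\le C$.

The convex hull of $J_1\cup J_2$ has length at most $4|\mathsf M|$. Since $J_1$ is not quiet, (10) gives $\Sigma_\ell(\mathsf M)\ge c_0|\mathsf M|/2$. Hence $\Psi_{J_1J_2}=1$.

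Divide $G$ into $K^{10}$ equal windows $W$, and put
$$F_W=\Big(2\sum_{\text{separated pairs in }W}u_{J_1}u_{J_2}\Psi_{J_1J_2}\Big)^{1/2}.$$
Pairs that are not separated lie within distance $|W|K^{-10}$ of each other. Their contribution to $\operatorname{len}(W)^2$ has mean $O(|W|^2K^{-10})$. Squaring the sum over $\mathcal T$ in each window, we obtain
$$\sum_{J\in\mathcal T}u_J\le\sum_WF_W+O_{L^1}(|G|K^{-5}).\tag{15}$$

*Step 3: averaging.* Each $F_W$ is tame on $W$, and $F_W\prec|W|$. Take $d$ from Lemma 12. Lemma 9 gives
$$\sum_W(F_W-\mathbb A_dF_W)\prec|W|K^5=|G|K^{-5}.$$
By Cauchy–Schwarz and Lemma 12,
$$\mathbb A_dF_W\le\varepsilon\big(\mathbb A_d[\operatorname{len}(W)^2]\big)^{1/2}+O_{L^1}(|W|N^{-\beta/4}).$$
Finally, apply Lemma 9 to the bricks of $W$. Replacing $\phi$ by $\phi+P$ changes $\operatorname{len}(W)$ by a quantity $\prec(b|W|)^{1/2}\le|W|K^{-5}$. Therefore
$$\big(\mathbb A_d[\operatorname{len}(W)^2]\big)^{1/2}\le\operatorname{len}(W)+O_{L^1}(|W|K^{-4}).$$
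Sum over $W$, and use (14) and (15). ∎

We can now bound the cancellation at one scale by a small multiple of the cancellation at slightly smaller scales.

**Proposition 15.** Let $0<\varepsilon\le1/2$. Let $I^+$ be dyadic of length $N$. Let $I^-$ be the adjacent interval on its left of length $iN$, where $1\le i\le K$. Then
$$\operatorname{ov}(I^-,I^+)\le2\varepsilon\big(\operatorname{len}(I^+)-u_{I^+}\big)+2\operatorname{qu}(I^+)+\mathcal E,\qquad\mathbb E\mathcal E\le C_\varepsilon NK^{-1/2}.$$

*Proof.* The variables $Z$ enter only through (10), so by stationarity we may take $I^+=[0,N)$. Put $p=\operatorname{ov}(I^-,I^+)$, and assume $p>0$. Define
$$f(t)=\tfrac12\big(u(0,t)+u(0,N)-u(t,N)\big).$$
Then $f(0)=0$, $f(-iN)=p$ and $f(N)=u_{I^+}\ge p$. Also $|f(t)-f(t')|\le u(t,t')$.

Cut $I^-$ into at most $K^3$ pieces $G'$ of length $N/K^2$. Cut $I^+$ into $K^4$ pieces $G$ of length $N/K^4$. Let $f[G]$ be the real interval between the values of $f$ at the endpoints of $G$, and define $f[G']$ likewise.

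In a tree, $f(t)$ is the position of the projection of $o_t$ onto the geodesic $[o_0,o_N]$. So tree approximation gives
$$|f[G']\cap f[G]|\le\operatorname{ov}(G',G)+C.\tag{16}$$

For each endpoint $t$ of a piece of $I^+$, put $\mu(t)=\min(p,\max_{t''\le t}f(t''))$, where $t''$ also runs over these endpoints. For $G=[a,a')$, put $\Delta_G=[\mu(a),\mu(a')]$. These intervals tile $[0,p]$. Each nondegenerate $\Delta_G$ lies in $f[G]$, so $|\Delta_G|\le u_G$.

Let $G_*=[a_*,a_*')$ be the last piece with nondegenerate $\Delta_G$. Call $G$ *exceptional* in any of these cases:

- $G=G_*$;
- $G\subset[0,N/K)$;
- the interior of $\Delta_G$ contains the value of $f$ at an endpoint of some $G'$.

At most $3K^3$ pieces are exceptional. By Cauchy–Schwarz and (6), the sum of their $u_G$ has mean $O(NK^{-1/2})$.

The values of $f$ at the endpoints of the pieces $G'$ run from $p$ to $0$. So every other nondegenerate $\Delta_G$ lies in a single $f[G']$. Apply (16) and Proposition 14. The errors from all pairs $(G',G)$, of which there are at most $K^7$, have total mean $O_\varepsilon(N/K)$. Hence
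$$p\le\varepsilon\operatorname{len}([0,a_*))+\operatorname{qu}(I^+)+\mathcal E.$$

Finally, $f(a_*)\le p$, and the triangle inequality gives $u(a_*,N)\ge u_{I^+}-f(a_*)$. Thus
$$\operatorname{len}([0,a_*))\le\operatorname{len}(I^+)-u(a_*,N)\le\operatorname{len}(I^+)-u_{I^+}+p.$$
Insert this and absorb $\varepsilon p$ into the left side. ∎

## 7. Proofs of the main results

*Proof of Theorem 2.* Fix $0<\varepsilon\le1/2$, and apply Lemma 11 with $\delta=\varepsilon^2$. Let $N_0$ be a large power of two. Put $N_{j+1}=K_jN_j$, where $K_j$ and $b_j$ are the values of $K$ and $b$ at $N=N_j$.

The numbers $\log N_j$ grow by a factor of at least $1+\gamma/2$ at each step. So any given number belongs to at most $C_1$ of the ranges $[b_j,N_{j+1}]$, where $C_1$ is an absolute constant. In particular, $C_1$ does not depend on $\varepsilon$.

Fix $\mathsf N=N_n$. For a power of two $l\le\mathsf N$, let $\mathcal U(l)$ be the sum of $u_D$ over the dyadic $D\subset[0,\mathsf N)$ of length $l$. It is nonincreasing in $l$.

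Let $\mathcal B$ be the union of all intervals $D\subset[0,\mathsf N)$ with $\sum_{t\in D}Z(t)>c_0|D|/10$. It contains every quiet brick in $[0,\mathsf N)$, at every level $j<n$. The Hardy–Littlewood maximal inequality gives $\mathbb E|\mathcal B|\le C\varepsilon^2\mathsf N$. By Cauchy–Schwarz,
$$\mathcal U_{\mathcal B}:=\sum_{t\in\mathcal B}u_t\quad\text{satisfies}\quad\mathbb E\,\mathcal U_{\mathcal B}\le C\varepsilon\mathsf N.$$

Let $I\subset[0,\mathsf N)$ be dyadic of length $N_{j+1}$, with consecutive subintervals $I_1,\dots,I_{K_j}$ of length $N_j$. Put
$$\operatorname{loss}(I)=\sum_iu_{I_i}-u_I=2\sum_{i\ge2}\operatorname{ov}(I_1\cup\dots\cup I_{i-1},I_i).$$
The losses over all such $I$ and all $j<n$ add up to $\mathcal U(N_0)-\mathcal U(\mathsf N)$.

The losses of the intervals $I\subset\mathcal B$ telescope inside the maximal such intervals. Their total is at most $\mathcal U_{\mathcal B}$.

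To all other $I$ we apply Proposition 15, and we sum its three terms separately.

- The first terms total at most $4\varepsilon\sum_j\big(\mathcal U(b_j)-\mathcal U(N_j)\big)\le4C_1\varepsilon\,\mathcal U(1)$.
- A cell contributes to a quiet term at level $j$ only if its brick lies in $\mathcal B$ and its dyadic interval of length $N_{j+1}$ does not. The largest dyadic interval in $\mathcal B$ containing the cell then has length in $[b_j,N_{j+1})$. This happens for at most $C_1$ levels. So the quiet terms total at most $4C_1\mathcal U_{\mathcal B}$.
- The errors have total mean at most $C_\varepsilon\mathsf N\sum_jK_j^{-1/2}$. This is at most $\varepsilon\mathsf N$ if $N_0$ is large in terms of $\varepsilon$.

Take expectations, divide by $\mathsf N$, and let $n\to\infty$. We obtain
$$0\le\frac1{N_0}\,\mathbb Eu_{[0,N_0)}-mL_\phi\le C\varepsilon,\tag{17}$$
where $C$ depends only on $v$, and $N_0$ depends only on $v$ and $\varepsilon$.

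Inequality (17) also holds for the i.i.d. sequence. By Lemma 6, the two finite-scale averages differ by at most $\varepsilon$ once $s$ is large. Hence $m|L_\phi-L_{\rm iid}|\le C\varepsilon$.

By (6) and Lemma 7(a), $mL_{\rm iid}\asymp1$. Also $m\asymp(4-E^2+\lambda^{4/3})/\lambda^2$. Rescaling $\varepsilon$ proves both assertions. ∎

*Proof of Theorem 1.* Let $a\neq0$ be the top Fourier coefficient of $v$. Herman's subharmonicity argument [H], in the variable $e^{2\pi ix_r}$, gives $L_\phi\ge\log(\lambda|a|)$. This proves the claim for $\lambda\ge\lambda_1:=2/|a|$.

For $\lambda\le\lambda_1$, apply Theorem 2 with $\varepsilon=1/2$ to the function $\lambda_1v$. It gives $L_\phi\ge c\lambda^2$ whenever $r>s_0$. ∎

*Proof of Corollary 3.* For irrational $\omega$, the skew-shift is minimal and ergodic. By the Ishii–Pastur theorem [PF], for almost every $x$ there is no absolutely continuous spectrum where $L>0$. For minimal systems with continuous sampling function, the absolutely continuous spectrum does not depend on $x$ [LS]. This proves part 1.

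By the theorems of Oseledets and Fubini, for almost every $x$ and almost every $E\in(-2,2)$ there is a solution that decays exponentially at $+\infty$. Averaging the half-line spectral measures over the boundary condition gives Lebesgue measure [SiW]. So for almost every boundary condition, the spectral measure in $(-2,2)$ is carried by such energies. At those energies every polynomially bounded solution decays exponentially. This proves part 2.

Part 3 is (7) at $E=\pm2$, where $m\asymp\lambda^{-2/3}$. It is trivial for $\lambda>1$. ∎
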